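\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\H}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\G}{\mathrm G}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm U}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\newcommand{\ip}{\mathbin{\lrcorner}}
\newcommand{\scrL}{\mathscr L}
\newcommand{\scrH}{\mathscr H}
\newcommand{\scrP}{\mathscr P}
\newcommand{\scrF}{\mathscr F}
\newcommand{\scrZ}{\mathscr Z}
\newcommand{\scrC}{\mathscr C}
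\newcommand{\scrU}{\mathscr U}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{$\G_2$-instantons on the $7$-sphere beyond the Hopf fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct irreducible $\G_2$-instantons with structure group $\SU(2)$ on the round 7-sphere that are not pulled back by any Hopf fibration, and prove that their Chern-Simons values are dense modulo the integers. Each is a superposition of $N$ hyperbolic monopoles of large mass, lifted to $S^7$ by $N$ different quaternionic Hopf fibrations. The limiting interaction energy turns out to be the sum of the mutual distances of $N$ points on $S^2.$
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

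\subsection{Background}
Give the unit sphere $S^7\subset\R^8$ its standard nearly parallel $\G_2$-structure $\phi,$ with dual 4-form $\psi.$ A connection $A$ over $S^7$ is a \emph{$\G_2$-instanton} if
\begin{equation}\label{instanton}
\psi\wedge F_A=0.
\end{equation}
This is equivalent to the cone over $A$ being a $\Spin(7)$-instanton on $\R^8\setminus\{0\}.$ The solutions of (\ref{instanton}) are therefore the models for isolated singularities in the eight-dimensional gauge theory of Donaldson and Thomas \cite{dt}. Their classification is the analogue of the problem solved on $S^4$ by the ADHM construction \cite{adhm}.

The main source of solutions is the pair of Hopf fibrations
\[
S^7\longrightarrow\CP^3\longrightarrow S^4.
\]
Anti-self-dual (ASD) connections on $S^4,$ and more generally Hermitian-Yang-Mills connections on $\CP^3,$ pull back to $\G_2$-instantons, which can then be rotated by $\Spin(7).$ Waldron \cite{waldron} computed the infinitesimal deformations of the pullbacks from $S^4$ and determined the component of the moduli space containing the unit-charge instanton. Han and Wen \cite{hanwen} have since found the Morse index of that instanton.

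The Chern-Simons value $CS(A)$ of a $\G_2$-instanton is a multiple of its Yang-Mills energy. With the normalization (\ref{csdef}) below, it is an integer for the pullback of any $\SU(n)$-connection. A conjecture of Donaldson \cite[Conjecture 6.3]{waldron} proposes the converse: a $\G_2$-instanton with integral Chern-Simons value should be a rotated pullback from $\CP^3.$ The question of whether there are solutions unrelated to any fibration is raised alongside it.

For larger structure groups there is a classical solution of this kind, namely the canonical connection on $\Spin(7)/\G_2.$ It is the link at infinity of the octonionic instanton \cite{fairlienuyts,fubininicolai}; see also \cite{harlandnolle}. For the basic structure group $\SU(2),$ to our knowledge, every solution in the literature is a pullback. This left open the possibility that in rank two the whole moduli space is governed by holomorphic bundles on $\CP^3,$ and that the energy is quantized, as it is for instantons on $S^4.$ We show that both statements fail.

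\subsection{Summary}
Our main result is the following.

\begin{thm}\label{thm:dense}
Let $\mathscr M$ be the set of smooth, irreducible $\G_2$-instantons $B$ on the round $S^7,$ with structure group $\SU(2),$ such that $Y\ip F_B\not\equiv0$ for every nonzero Killing field $Y.$ Then $CS(\mathscr M)$ is dense in $\R/\Z.$
\end{thm}

\noindent
No element of $\mathscr M$ is a pullback under a complex or quaternionic Hopf fibration, in any position. Theorem \ref{thm:dense} follows from a more precise statement. For points $p_1,\dots,p_N$ of the unit sphere $S^2\subset\R^3,$ put
\begin{equation}\label{sumdist}
S(p)=\sum_{i<j}|p_i-p_j|.
\end{equation}
Maximizing $S$ is a well-known problem of Fejes T\'oth \cite{fejestoth}; see also \cite{bermanhanes}. The maximum $M_N$ equals $2,$ $3\sqrt3,$ and $4\sqrt6$ for $N=2,3,$ and $4.$

\begin{thm}\label{thm:main}
Let $N\geq2,$ and let $M$ be either $M_N$ or $N\cot(\pi/2N).$ For every sufficiently large even integer $w,$ there exists $B_w\in\mathscr M$ with
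\[
CS(B_w)=Nw+M+o(1)\qquad(w\to\infty).
\]
\end{thm}

\noindent
The second value of $M$ comes from the regular $N$-gon. Both cases are instances of Theorem \ref{thm:general}, which applies to symmetric local maxima of $S.$

In \S\ref{sec:conventions}-\ref{sec:monopoles}, we fix conventions and describe the building block. This is the hyperbolic monopole of unit charge \cite{atiyah,chakrabarti,nash}, viewed as an ASD instanton of charge $w$ on $S^4.$ For large $w,$ its pullback to $S^7$ concentrates along a circle of associative great spheres, and is nearly abelian elsewhere.

In \S\ref{sec:approx}, we superpose $N$ rotated copies of this block. The rotations preserve a common symmetry group $\Sp(1)\times\U(1),$ but they move the Hopf fibration, and the resulting positions are parametrized by $S^2.$ The central computation, Proposition \ref{prop:interaction}, shows that two copies at $p_1$ and $p_2$ contribute exactly $|p_1-p_2|$ to the limiting Chern-Simons value.

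In \S\ref{sec:perturb}, we reduce (\ref{instanton}) to finding a critical point of a function of finitely many variables. The symmetry makes four-dimensional Sobolev inequalities available, so that $L^2$ estimates suffice. In \S\ref{sec:global}, we find the critical point by maximization and prove the theorems.

Several of the methods have precedents. The superposition of monopoles along their abelian far fields is due to Taubes \cite{jaffetaubes}, and was carried out on hyperbolic space by Sibner and Sibner \cite{sibner}. Our perturbation scheme is modelled on \cite{taubes82}, and the finite-dimensional reduction is of the type used by Floer and Weinstein \cite{floerweinstein}. The idea that monopoles of large mass concentrate in codimension three along calibrated submanifolds is due to Donaldson and Segal \cite{donaldsonsegal}; see also Li \cite{li}. Walpuski \cite{walpuski} glued instantons of fixed charge along a single associative submanifold, using a Fueter section and allowing the $\G_2$-structure to vary. Here the structure is fixed and the charge is the large parameter.

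\section{Conventions}\label{sec:conventions}

\subsection{The Cayley form and its symmetries}
Write $(e_0,e_1,e_2,e_3)=(1,\bi,\bj,\bk),$ and identify $\C$ with $\R\oplus\R\bi.$ On $\R^8=\H\oplus\H,$ consider the hyperk\"ahler triple
\[
I_1(x,y)=(\bj y,\bj x),\qquad I_2(x,y)=(\bk y,\bk x),\qquad I_3(x,y)=(\bi x,\bi y),
\]
with K\"ahler forms $\Omega_a=\LA I_a\cdot,\cdot\RA.$ Set
\[
\Psi=\tfrac12\left(\Omega_1^2+\Omega_2^2-\Omega_3^2\right),\qquad \phi=\vec r\ip\Psi|_{S^7},\qquad\psi=\Psi|_{S^7}.
\]
Up to an orthogonal change of coordinates, these are the forms of \cite{waldron}. We have $d\phi=4\psi,$ and $S^7$ is oriented by $\phi\wedge\psi.$

On $\H,$ let $\omega_a(X,Y)=\LA Xe_a,Y\RA$ and $\vol=\frac12\omega_1^2=-dx^{0123}.$ Then
\begin{equation}\label{cayley}
\Psi=\vol^x+\vol^y-\sum_{a=1}^3\omega_a^x\wedge\omega_a^y.
\end{equation}
To see this, put $\ell=dx^{01}+dx^{23},$ so that $-\frac12\Omega_3^2=\vol^x+\vol^y-\ell^x\wedge\ell^y.$ The form $-\frac12(\Omega_1^2+\Omega_2^2)$ pairs $\Lambda^2\H_x$ with $\Lambda^2\H_y$ through the sum of the actions of $\bj$ and $\bk$ by left multiplication. This sum is $2$ on each $\omega_a,$ is $-2$ on $\ell,$ and vanishes on their orthogonal complement, which gives (\ref{cayley}).

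By (\ref{cayley}), the maps $(x,y)\mapsto(ax\bar c,by\bar c),$ for $a,b,c\in\Sp(1),$ belong to $\Spin(7).$ We shall work throughout with the action of
\[
G=\Sp(1)\times\U(1),\qquad(c,e^{\bi\varphi})\cdot(x,y)=(x\bar c,\,e^{\bi\varphi}y\bar c).
\]
Its Lie algebra is spanned by the vector fields $R_a=(xe_a,ye_a)$ and $V=(0,\bi y).$ The $\Sp(1)$ factor acts freely, with quotient $S^4.$ Writing $|x|=\cos t$ and $|y|=\sin t,$ we obtain from (\ref{cayley})
\begin{equation}\label{cos4t}
\phi(R_1,R_2,R_3)=-\cos4t.
\end{equation}
In particular, the $\Sp(1)$-orbits with $t=\pi/4$ are associative.

\subsection{Instantons and the Chern-Simons functional}
Every $\SO(3)$-connection on $S^7$ lifts uniquely to $\SU(2).$ We may therefore work with adjoint bundles, whose fiber is $\Im\H$ with $|\bi|=1.$ Define
\begin{equation}\label{csdef}
CS(A)=-\frac1{8\pi^4}\int_{S^7}\phi\wedge\LA F_A\wedge F_A\RA,\qquad E(A)=*(\psi\wedge F_A).
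\end{equation}
For an instanton, $CS(A)=\|F_A\|^2/8\pi^4,$ where $\|\cdot\|$ denotes the $L^2$ norm. By the computation in \cite[\S6.2]{waldron}, the relative functional used there is $CS(A)-CS(A_1),$ and the pullback of a Hermitian-Yang-Mills $\SU(2)$-connection has $CS=c_2\in\Z.$

The Bianchi identity gives $D_A^*E(A)=0$ for every connection. With $Q(a)=*(\psi\wedge a\wedge a),$ Stokes's theorem gives
\begin{equation}\label{csexpansion}
CS(A+a)-CS(A)=-\pi^{-4}\left(E(A)+\tfrac12*(\psi\wedge D_Aa)+\tfrac13Q(a),\ a\right)_{L^2}.
\end{equation}
The deformation operator acts on pairs consisting of a 0-form and a 1-form, by
\[
\scrL_A(u,a)=\left(D_A^*a,\ D_Au+*(\psi\wedge D_Aa)\right).
\]
It is self-adjoint and has the symbol of the Dirac operator. Let $\scrL_0$ be the same operator on real-valued forms.

\begin{lemma}\label{lemma:abelian}
The kernel of $\scrL_0$ consists of the pairs $(u,0)$ with $u$ constant. Every non-flat $\SU(2)$-instanton on $S^7$ is irreducible.
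\end{lemma}
\begin{proof}
If $a$ is real and $\psi\wedge da=0,$ then
\[
\|da\|^2=-\int\phi\wedge da\wedge da=-4\int\psi\wedge a\wedge da=0.
\]
So abelian instantons are flat. Holonomy groups over $S^7$ are connected, and the second claim follows. If $\scrL_0(u,a)=0,$ then $d^*du=0,$ so $u$ is constant. Hence $a$ is harmonic, and vanishes.
\end{proof}

\subsection{The Hopf fibration}
The Hopf map of the triple $(I_1,I_2,I_3)$ is
\[
\Pi=(n,\zeta):S^7\to S^4\subset\Im\H\oplus\C,\qquad n=\bar y\bi y-\bar x\bi x,\qquad\zeta=2(y\bar x)_\C,
\]
where the subscript denotes orthogonal projection to $\C.$ The group $G$ acts on the target by $(n,\zeta)\mapsto(cn\bar c,e^{\bi\varphi}\zeta).$ Introduce coordinates by
\[
n=\nu\tanh r,\quad\nu\in S^2,\qquad\zeta=e^{\bi\theta}/\cosh r,
\]
and let $\sigma$ be the area form in the variable $\nu.$ The metric of $S^4$ is conformal to the product metric $dr^2+\sinh^2r\,g_{S^2}+d\theta^2$ on $H^3\times S^1.$

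At $o=(1,1)/\sqrt2,$ the horizontal vectors are $(X,-X)/\sqrt2$ for $X\in\H.$ On them,
\[
d\theta=-2X_1,\qquad dn=2(-X_0,X_3,-X_2).
\]
It follows that the $\Omega_a$ are self-dual on horizontal spaces if $S^4$ is oriented by $dr\wedge d\theta\wedge\sigma.$ We use this orientation. The fibers of $\Pi$ are then associative, and ASD connections pull back to $\G_2$-instantons \cite[Lemma 4.1]{waldron}. We usually omit $\Pi^*$ from the notation.

The preimage of the circle $\{n=0\}$ is the free $G$-orbit
\[
O=\{(u,e^{\bi\theta}u)/\sqrt2\mid u\in\Sp(1),\ \theta\in\R\}.
\]
It is foliated by fibers of $\Pi,$ which are also $\Sp(1)$-orbits. We orient it by $\phi\wedge d\theta,$ so that $\int_O\phi\wedge d\theta=4\pi^3.$

\section{Monopoles}\label{sec:monopoles}

In this section, we recall the building block and its two limits as $w\to\infty.$

\subsection{The hyperbolic monopole}
Let $w>0$ be an even integer, and put
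\[
m=w+1,\qquad K=\frac{m\sinh r}{\sinh mr},\qquad H=m\coth mr-\coth r.
\]
On the trivial $\Im\H$-bundle over $\{\zeta\neq0\},$ define
\[
A^w=-\tfrac12(1-K)\,\nu\,d\nu+\tfrac12H\,\nu\,d\theta.
\]
This connection is smooth across $r=0.$ It is $G$-invariant if $(c,e^{\bi\varphi})$ acts on the fiber by conjugation by $c.$ Its curvature $F^w$ is given by
\begin{equation}\label{curvature}
2F^w=f^w\nu+dK\wedge\nu\,d\nu+HK\,d\nu\wedge d\theta,\qquad f^w=dH\wedge d\theta-(1-K^2)\sigma.
\end{equation}
The identities $H'=(1-K^2)/\sinh^2r$ and $K'=-HK$ say that $F^w$ is ASD, so $\psi\wedge F^w=0.$ Also,
\begin{equation}\label{density}
\LA F^w\wedge F^w\RA=-\tfrac12\,d\left(H(1-K^2)\right)\wedge d\theta\wedge\sigma.
\end{equation}
Hence $\mu_w=-\LA F^w\wedge F^w\RA/4\pi^2$ is a positive measure on $S^4$ of total mass $w.$ For each $\varepsilon>0,$ the mass of $\{r\geq\varepsilon\}$ is bounded independently of $w.$

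\subsection{The Dirac monopole}
Off $O,$ split the trivial bundle as $\R\nu\oplus L_0,$ where $L_0=\nu^\perp$ has complex structure $i=\nu\times(\cdot).$ The connection
\[
A^D=-\tfrac12\nu\,d\nu+\tfrac12(1-\coth r)\,\nu\,d\theta
\]
preserves this splitting. It is smooth on all of $S^7\setminus O,$ because $1-\coth r$ is $|\zeta|^2$ times a smooth function near $\zeta=0.$ Its curvature on $L_0$ is $if,$ where
\[
f=-d(\coth r)\wedge d\theta-\sigma,\qquad\psi\wedge f=0.
\]
Applying Stokes's theorem on $\{r\geq\varepsilon\}$ and letting $\varepsilon\to0,$ we obtain
\begin{equation}\label{flux}
\int_{S^7}d\gamma\wedge f=-4\pi\int_O\gamma
\end{equation}
for every smooth 4-form $\gamma.$ The two connections are related by
\begin{equation}\label{farfield}
A^w=A^D+\tfrac12w\,\nu\,d\theta+W^w,\qquad W^w=\tfrac12K\nu\,d\nu+\tfrac12m(\coth mr-1)\,\nu\,d\theta.
\end{equation}
The remainder $W^w$ decays exponentially in $wr.$

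Let $\tau$ be a local $G$-invariant unit section of $L_0,$ and write $\nabla^D\tau=ib\,\tau.$ For $Y\in\Im\H,$ let $R_Y=(xY,yY).$ The derivative of $\tau$ along $R_Y$ is $2\tau\times Y,$ and along $V$ it is zero. Therefore
\begin{equation}\label{moment}
b(R_Y)=-2\LA\nu,Y\RA,\qquad b(V)=1-\coth r.
\end{equation}

\subsection{The Euclidean limit}\label{ss:euclid}
Put $Z=wn$ and rescale $\theta$ by $w.$ Then $A^w$ converges smoothly on compact sets to the Prasad-Sommerfield monopole
\[
A^\infty=-\frac12\left(1-\frac{|Z|}{\sinh|Z|}\right)\nu\,d\nu+\Phi^\infty d\theta,\qquad\Phi^\infty=\frac12\left(\coth|Z|-\frac1{|Z|}\right)\nu.
\]
We regard this as an ASD connection on the horizontal space $\R^4\subset T_oS^7,$ and pull it back to $T_oS^7.$ Let $\scrL_\infty$ be its deformation operator for the constant $\G_2$-structure, acting on pairs $s=(u,a)$ that depend only on $Z\in\R^3.$ Let $\scrH$ be the space of such pairs with
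\[
\int_{\R^3}|\nabla s|^2+|[\Phi^\infty,s]|^2+(1+|Z|)^{-2}|s|^2<\infty.
\]
Compactly supported pairs are dense in $\scrH.$ By Hardy's inequality, the third term is controlled by the first.

The vector fields $Y_\alpha$ on $S^7$ obtained by projecting $(e_\alpha x,0),$ for $\alpha=0,\dots,3,$ are $G$-invariant. Their horizontal parts at $o$ form a basis of $\R^4.$ Define
\[
\kappa_\alpha=Y_\alpha(o)\ip F_{A^\infty}.
\]
These 1-forms are $O(|Z|^{-2}),$ and belong to $L^2\cap\scrH.$

\begin{lemma}\label{lemma:taubes}
The pairs $(0,\kappa_\alpha)$ form a basis for the kernel of $\scrL_\infty$ in $\scrH.$ They are $L^2$-orthogonal to $\scrL_\infty(\scrH).$
\end{lemma}
\begin{proof}
The vertical space is associative, and $\phi$ identifies it with $\Lambda^{2+}\R^4.$ Under this identification, $\scrL_\infty$ is the sum of the ASD deformation operator $D:\Lambda^1\to\Lambda^0\oplus\Lambda^{2+}$ and its adjoint. Since $A^\infty$ is ASD, we have $\|D^*s\|^2=\|\nabla s\|^2+\|[\Phi^\infty,s]\|^2,$ so $D^*$ is injective.

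The operator $D$ is the gauge-fixed linearization of the Bogomolny equation. Taubes \cite{taubes83} proved that at a monopole of charge $k,$ its kernel in the completion of $C_c^\infty$ under $\|\nabla s\|+\|[\Phi,s]\|$ has dimension $4k$; see also \cite[Ch.~3]{atiyahhitchin}. Here $k=1,$ and the $\kappa_\alpha$ are four independent elements of the kernel. The last assertion follows by integration by parts and density.
\end{proof}

\section{Approximate instantons}\label{sec:approx}

In this section, we superpose $N$ monopoles and compute the Chern-Simons value of the result.

\subsection{Construction}\label{ss:construction}
For $q_j\in\H^\times,$ $j=1,\dots,N,$ define
\[
g_j(x,y)=\frac{(q_jx,y)}{|(q_jx,y)|},\qquad p_j=q_j^{-1}\bi q_j\in S^2,\qquad\delta_j=\log|q_j|.
\]
The diffeomorphism $g_j$ of $S^7$ commutes with $G.$ It differs from an automorphism of $\phi$ by $O(|\delta_j|)$ in every $C^k$ norm. A subscript $j$ on $n,r,\nu,\theta,f,$ or $f^w$ will denote pullback by $g_j.$ We also set $O_j=g_j^{-1}(O)$ and $L_j=g_j^*L_0,$ the latter with the connection $g_j^*A^D.$ When $\delta_j=0,$ we have
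\begin{equation}\label{nj}
n_j=\bar y\bi y-\bar xp_jx,\qquad O_j=\{(u,e^{\bi\theta}q_ju)/\sqrt2\}.
\end{equation}

Fix $d>0$ and $0<\eta\leq1.$ Our parameter space $\scrP=\scrP(w,d,\eta)$ is the manifold of tuples $\lambda=(q_j,v_{ij})$ such that
\begin{itemize}
\item $q_j\in\H^\times/\{\pm1\},$ with $w|\delta|^2<\eta^2$ and $|p_i-p_j|>d$ for $i\neq j$;
\item $v_{ij}\in\Im\H$ is a unit vector orthogonal to $p_i-p_j,$ for each $i\neq j.$
\end{itemize}
Below, $w$ is large. The constants $C,c>0$ may depend on $N$ and $d,$ but not on $w,\lambda,$ or $\eta.$ Terms written $o(1)$ tend to zero as $w\to\infty,$ uniformly in $\lambda.$

Choose $r_0>0$ so small that the tubes $U_j=\{r_j<3r_0\}$ have disjoint closures and avoid $\{|x||y|<1/4\}.$ Write $u=x/|x|.$ By (\ref{nj}), if $r_0$ is small enough, the projection of $\bar uv_{ij}u$ to $L_i$ has length at least $1/2$ on $U_j.$ Normalizing it gives a $G$-invariant unit section $\tau_{ij}$ of $L_i|_{U_j}.$ Set
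\[
\nabla\tau_{ij}=ib_{ij}\tau_{ij},\qquad\tau_j=\bigotimes_{i\neq j}\tau_{ij},\qquad b_j=\sum_{i\neq j}b_{ij}.
\]
The real 1-forms $b_j$ are uniformly bounded with all derivatives, and $db_j=\sum_{i\neq j}f_i.$

Over $S^7\setminus\bigcup O_j,$ take the bundle $\R\oplus L,$ where $L=\bigotimes_iL_i,$ with its product connection. Over $U_j,$ take the trivial $\Im\H$-bundle. Identify the two over $U_j\setminus O_j$ by
\[
\nu_j\mapsto1\in\R,\qquad v\mapsto e^{iw\theta_j}\,v\otimes\tau_j\quad(v\in L_j).
\]
This is $G$-equivariant if we twist the natural action on $L$ by the character $e^{iw\varphi}.$ In the trivialization over $U_j,$ the product connection becomes
\[
g_j^*A^D+\tfrac12(w\,d\theta_j+b_j)\,\nu_j.
\]
Fix a smooth function $\chi:[0,\infty)\to[0,1],$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty).$ Put $h_j=1-\chi(wr_j).$ On $U_j,$ define
\begin{equation}\label{approx}
A_\lambda=g_j^*\Big(A^w-\big(1-\chi(r/r_0)\big)W^w\Big)+\tfrac12h_j\,b_j\,\nu_j.
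\end{equation}
By (\ref{farfield}), this agrees with the product connection where $r_j\geq2r_0.$ We have thus defined a smooth $G$-invariant connection $A=A_\lambda$ on a bundle over $S^7.$ Since $w$ is even, it does not depend on the signs of the $q_j.$

\subsection{Estimates}
Let
\[
\rho=w^{-1}+\operatorname{dist}\Big(\cdot\,,\bigcup O_j\Big).
\]
Off $\bigcup O_j,$ write $\nu$ for the unit section of the summand $\R,$ and use the superscript $\perp$ for components in $L.$

\begin{lemma}\label{lemma:error}
The connection $A=A_\lambda$ satisfies
\begin{equation}\label{pointwise}
|F_A|\leq C\rho^{-2},\qquad|E(A)|\leq C\left(|\delta|\rho^{-2}+we^{-cw\rho}\right).
\end{equation}
Where $w\rho$ is sufficiently large, it also satisfies
\begin{equation}\label{offdiag}
|F_A^\perp|+w|\nabla_A\nu|\leq Cw^2e^{-cw\rho}.
\end{equation}
Consequently,
\begin{equation}\label{errornorm}
\|E(A)\|\leq C\left(w^{1/2}|\delta|+w^{-1/2}\right),\qquad\|\rho E(A)\|=o(1).
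\end{equation}
\end{lemma}
\begin{proof}
Outside the tubes, $F_A=\frac12\sum_if_i\,\nu.$ On $U_j,$ the cutoff of $W^w$ is exponentially small in $w.$ Using $D_{A^w}\nu=K\,d\nu,$ we find
\begin{equation}\label{approxcurv}
F_A=g_j^*F^w+\tfrac12db_j\,\nu_j+O(we^{-cw\rho}).
\end{equation}
The bounds on $F_A,$ $F_A^\perp,$ and $\nabla_A\nu$ now follow from (\ref{curvature}). The forms $g_j^*F^w$ and $f_j$ are annihilated by wedging with $g_j^*\psi=\psi+O(|\delta|),$ which gives the bound on $E(A).$ Integrating, and recalling that $O_j$ has codimension three, we obtain (\ref{errornorm}).
\end{proof}

\subsection{Interaction of two monopoles}
Suppose that $\delta=0.$ Two invariant unit sections of $L_i|_{O_j}$ differ by a constant, so $b_{ij}|_{O_j}$ does not depend on $v_{ij}.$ Define
\begin{equation}\label{interaction}
\mathscr I_{ij}=\frac1{8\pi^4}\left(-\frac12\int_{S^7}\phi\wedge f_i\wedge f_j+2\pi\int_{O_j}\phi\wedge b_{ij}+2\pi\int_{O_i}\phi\wedge b_{ji}\right).
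\end{equation}

\begin{prop}\label{prop:interaction}
We have $\mathscr I_{ij}=|p_i-p_j|.$
\end{prop}
\begin{proof}
Take $(i,j)=(1,2),$ and put $k=|p_1-p_2|^2/4.$ We abbreviate $c=\cos t$ and $s=\sin t$ during this proof. Consider the $G$-invariant 5-manifold
\[
\Sigma=\{(cu,\ se^{\bi\theta}q_2u)\mid0\leq t\leq\pi/4\}\cong S^3\times D^2.
\]
Write $\vartheta=du\,\bar u=\sum\vartheta_ae_a.$ Orient $\Sigma$ by $dt\wedge\vartheta_{123}\wedge d\theta,$ so that $\partial\Sigma=O_2$ by (\ref{cos4t}). On $\Sigma,$ we have
\[
n_1=\bar uzu,\qquad z=s^2p_2-c^2p_1.
\]
In terms of $X=\cos2t,$
\begin{equation}\label{zformulas}
|z|^2=k+(1-k)X^2,\qquad\LA p_2,z\RA=k-(1-k)X.
\end{equation}
In particular, $\Sigma$ is disjoint from $O_1.$ A unit vector $v$ orthogonal to both $p_1$ and $p_2$ gives an invariant section $\bar uvu$ of $L_1|_\Sigma.$ By (\ref{moment}), its connection form is
\[
b=-2\LA z/|z|,\vartheta\RA+(1-1/|z|)\,d\theta.
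\]
This form is smooth on $\Sigma,$ and restricts to $b_{12}$ on $O_2.$

\smallskip\noindent\emph{Step 1: reduction to $\Sigma.$}
By (\ref{flux}), the current
\[
\gamma\mapsto\int_{S^7}\gamma\wedge f_2+4\pi\int_\Sigma\gamma
\]
vanishes on exact 5-forms. By Hodge theory, it equals $\gamma\mapsto\int d\gamma\wedge\hat b$ for a $G$-invariant distributional 1-form $\hat b.$ Off $\Sigma,$ the form $\hat b$ is smooth and satisfies $d\hat b=f_2.$

The form $\gamma=\phi\wedge f_1$ is closed off $O_1,$ because $\psi\wedge f_1=0.$ Let $\chi_1$ be a cutoff function equal to $1$ near $O_1$ and supported away from $\Sigma.$ Evaluating the current on $(1-\chi_1)\gamma$ gives
\[
\int(1-\chi_1)\gamma\wedge f_2+4\pi\int_\Sigma\gamma=-\int d\chi_1\wedge\gamma\wedge\hat b.
\]
Applying (\ref{flux}) for $f_1$ to the 4-form $\chi_1\phi\wedge\hat b$ gives
\[
\int\chi_1\gamma\wedge f_2=\int d\chi_1\wedge\gamma\wedge\hat b+4\pi\int_{O_1}\phi\wedge\hat b.
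\]
Finally, Stokes's theorem on $\Sigma$ gives
\[
\int_{O_2}\phi\wedge b+\int_\Sigma\gamma=4\int_\Sigma\psi\wedge b.
\]
Substituting these three identities into (\ref{interaction}), we obtain
\begin{equation}\label{twoterms}
8\pi^4\mathscr I_{12}=8\pi\int_\Sigma\psi\wedge b+2\pi\int_{O_1}\phi\wedge(b_{21}-\hat b).
\end{equation}

\smallskip\noindent\emph{Step 2: the second term.}
For $Y$ in the Lie algebra of $G,$ let $\mu(Y)$ be the function on $S^7\setminus O_2$ given by (\ref{moment}) for $L_2.$ By invariance, both $\mu(Y)$ and $\hat b(Y)$ have differential $-Y\ip f_2$ on the connected set $S^7\setminus\Sigma.$ Their difference is therefore an $\mathrm{Ad}$-invariant linear function of $Y,$ which must vanish on $\mathfrak{sp}(1).$

At a point $(0,y),$ we have $V=R_Y$ with $Y=\bar y\bi y=\nu_2.$ At this point $\hat b(V)=\mu(R_Y)=-2,$ while $\mu(V)=0.$ Hence $\mu(V)-\hat b(V)\equiv2.$ It follows that $b_{21}-\hat b=2\,d\theta_1$ on $O_1,$ and the second term of (\ref{twoterms}) equals $16\pi^4.$

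\smallskip\noindent\emph{Step 3: the first term.}
An element of $\Sp(1)^3$ moves any point of $\Sigma$ to $(c,s),$ and the frame dual to $(dt,d\theta,\vartheta_a)$ to $(-s,c),$ $(0,sp_2),$ $(ce_a,se_a).$ Evaluating (\ref{cayley}) on these vectors yields
\[
\psi|_\Sigma=dt\wedge\Big(\sin4t\;\vartheta_{123}+cs(c^2-3s^2)\,d\theta\wedge\sum_a\LA p_2,e_a\RA\,\vartheta_{a+1}\wedge\vartheta_{a+2}\Big),
\]
with indices taken modulo $3.$ We have $cs\,dt=-dX/4,$ $\sin4t=4csX,$ and $c^2-3s^2=2X-1.$ Using (\ref{zformulas}), we calculate
\begin{align*}
\int_\Sigma\psi\wedge b
&=\pi^3\int_0^1\left(4X\Big(1-\frac1{|z|}\Big)+2(2X-1)\frac{k-(1-k)X}{|z|}\right)dX\\
&=\pi^3\int_0^1\frac d{dX}\Big(2X^2-2|z|-2X|z|\Big)\,dX\\
&=-2\pi^3(1-\sqrt k).
\end{align*}
Then (\ref{twoterms}) gives $\mathscr I_{12}=2\sqrt k,$ as required.
\end{proof}

\subsection{The Chern-Simons value}

\begin{prop}\label{prop:csapprox}
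We have
\[
CS(A_\lambda)=Nw+S(p)-2w|\delta|^2+o(1).
\]
\end{prop}
\begin{proof}
It suffices to argue along a sequence with $w\to\infty$ for which $\lambda$ converges. Note that $\delta\to0.$ Write
\[
\LA F_A\wedge F_A\RA=\sum_jg_j^*\LA F^w\wedge F^w\RA+\Theta.
\]

Consider the $j$th term of the sum. We may assume that $q_j$ is real. For $z\in S^4,$ let $\Lambda(\delta_j,z)$ be the value of $\Psi$ on the oriented unit 4-plane spanned by $g_j^{-1}\Pi^{-1}(z).$ By integration over the fibers, this term contributes $\int_{S^4}\Lambda(\delta_j,\cdot)\,d\mu_w$ to $CS(A).$ The function $\Lambda$ is smooth, at most $1,$ and equal to $1$ when $\delta_j=0.$ Hence $\Lambda=1-\delta_j^2\Lambda_2,$ with $\Lambda_2$ continuous. Over the circle $r=0,$ we apply (\ref{cos4t}) with $\tan t=e^{\delta_j}$ to obtain
\[
\Lambda=\frac2{\cosh^2\delta_j}-1=1-2\delta_j^2+O(\delta_j^4).
\]
Since $\mu_w/w$ concentrates on this circle and $w\delta_j^2\leq1,$ the contribution is $w-2w\delta_j^2+o(1).$

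We next consider $\Theta,$ discarding errors that are exponentially small in $L^1.$ By (\ref{density}), we may replace $g_i^*\LA F^w\wedge F^w\RA$ by $\frac14f_i\wedge f_i$ where $r_i\geq r_0.$ Outside the tubes, this gives $\Theta=\frac12\sum_{i<j}f_i\wedge f_j.$ On $U_j,$ the transgression formula for (\ref{approx}) gives
\[
\Theta=dT_j-\tfrac14\sum_{i\neq j}f_i\wedge f_i,\qquad T_j=\tfrac12h_j\,b_j\wedge f_j^w+\tfrac14h_j^2\,b_j\wedge db_j.
\]
We have $|f^w|\leq Cr^{-2},$ which is integrable, and $f^w\to f$ smoothly away from $O.$ Put $\chi_j=\chi(r_j/r_0).$ Dominated convergence and (\ref{flux}) yield
\begin{align*}
\int\chi_j\phi\wedge dT_j=\int d(\chi_j\phi)\wedge T_j
&\longrightarrow\int d(\chi_j\phi)\wedge\left(\tfrac12b_j\wedge f_j+\tfrac14b_j\wedge db_j\right)\\
&=\int\chi_j\phi\wedge\left(\tfrac12db_j\wedge f_j+\tfrac14db_j\wedge db_j\right)-2\pi\int_{O_j}\phi\wedge b_j.
\end{align*}
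On the support of $1-\chi_j,$ we may pass to the limit in $dT_j$ directly. Since $db_j=\sum_{i\neq j}f_i,$ we conclude that
\[
\int\phi\wedge\Theta\longrightarrow\frac12\sum_{i<j}\int\phi\wedge f_i\wedge f_j-2\pi\sum_j\int_{O_j}\phi\wedge b_j=-8\pi^4\sum_{i<j}\mathscr I_{ij}.
\]
The result follows from Proposition \ref{prop:interaction}.
\end{proof}

\section{Perturbation theory}\label{sec:perturb}

In this section, we solve the instanton equation near $A=A_\lambda$ up to a finite-dimensional obstruction, and identify the obstruction with the gradient of a function on $\scrP.$ All sections are assumed to be $G$-invariant. We write
\[
\|s\|_1^2=\|\nabla_As\|^2+\|s\|^2.
\]

\subsection{Basic inequalities}

\begin{lemma}\label{lemma:ineq}
There is a constant $R_0$ such that
\begin{gather}
\|s\|_{L^4}+\|s/\rho\|\leq C\|s\|_1,\label{sobolev}\\
w\,\|s^\perp\|_{L^2(\rho\geq R_0/w)}\leq C\|s\|_1,\label{mass}\\
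\|s\|_1^2\leq C\left(\|\scrL_As\|^2+\|s\|^2+w^2\|s\|^2_{L^2(\rho\leq R_0/w)}\right).\label{coercive}
\end{gather}
\end{lemma}
\begin{proof}
The function $|s|$ descends to $S^7/\Sp(1)=S^4.$ So (\ref{sobolev}) follows from Kato's inequality, the Sobolev inequality on $S^4,$ and Hardy's inequality in codimension three.

Invariance under $\U(1)$ means that $\nabla_Vs=[\Phi,s]+O(|s|),$ where $\Phi$ is the moment map of the lifted action. On $U_j,$ we have $\Phi=A(V),$ and outside the tubes,
\[
\Phi=\tfrac12\Big(w+\sum_i(1-\coth r_i)\Big)\nu.
\]
Thus $\Phi$ is a multiple of $\nu,$ with $|\Phi|\geq w/4$ when $w\rho$ is large. This proves (\ref{mass}).

Since $\scrL_A$ is of Dirac type, the Weitzenb\"ock formula gives
\[
\|\nabla_As\|^2\leq C\left(\|\scrL_As\|^2+\|s\|^2\right)+\int|\LA F_A\cdot s,s\RA|,
\]
where $F_A$ acts by Clifford multiplication and the Lie bracket. The $\nu$-component of $F_A$ involves only $s^\perp.$ On $\{\rho\geq R/w\},$ Lemma \ref{lemma:error} therefore gives
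\[
|\LA F_A\cdot s,s\RA|\leq CR^{-2}\left(w^2|s^\perp|^2+\rho^{-2}|s|^2\right).
\]
For large $R,$ this can be absorbed using (\ref{sobolev}-\ref{mass}). Elsewhere we use $|F_A|\leq Cw^2.$ After enlarging $R_0,$ we obtain (\ref{coercive}).
\end{proof}

\subsection{Rescaling}\label{ss:rescale}
Near $o,$ the set on which $x$ and $\zeta$ are real and positive is a slice for the action of $G,$ with coordinate $n.$ Fix a smooth frame of $TS^7$ along it, and transport it to $U_j$ by $g_j^{-1}.$ An invariant pair on $U_j$ is determined by its restriction to the slice, and integrals become integrals in $n$ against a smooth positive density. Define
\[
\tilde s(Z)=w^{-1/2}s(Z/w).
\]
Quantities that are measured in $L^2,$ such as $\nabla_As$ and $\scrL_As,$ are instead rescaled by $w^{-3/2}.$

Along the slice, the rescaled connections converge to $A^\infty.$ Along the orbits, invariance gives $\nabla_Ys=[A(Y),s]+O(|s|)$ for $Y$ in the Lie algebra of $G.$ Here $A(R_a)=O(1)$ and $w^{-1}A(V)\to\Phi^\infty.$ Hence the coefficients of the rescaled operators $\scrL_A$ converge on compact sets to those of $\scrL_\infty.$

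Consider a sequence with $w\to\infty$ and $\|s\|_1\leq C.$ By (\ref{sobolev}), a subsequence of the $\tilde s$ converges, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc},$ to some $s_\infty\in\scrH.$ The rescaled $\scrL_As,$ extended by zero, converge weakly in $L^2(\R^3)$ to $\scrL_\infty s_\infty.$

Define 1-forms supported in $U_j$ by
\[
\kappa_{j\alpha}=w^{-1/2}g_j^*(Y_\alpha\ip F^w)\big|_{U_j},\qquad\xi_{j\alpha}=\chi(wr_j)\,\kappa_{j\alpha}.
\]
After rescaling, these converge strongly in $L^2(\R^3)$ to $\kappa_\alpha$ and $\chi(|Z|)\kappa_\alpha,$ by dominated convergence. Note that
\begin{equation}\label{gram}
\mathscr G_{\alpha\beta}=\int_{\R^3}\chi(|Z|)\LA\kappa_\alpha,\kappa_\beta\RA
\end{equation}
is a positive-definite matrix. Applying the preceding paragraph to pairs $(v,0),$ and using the orthogonality in Lemma \ref{lemma:taubes}, we also obtain
\begin{equation}\label{coclosed}
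\sup_{\|v\|_1\leq1}\left|(D_Av,\kappa_{j\alpha})_{L^2}\right|=o(1).
\end{equation}

\subsection{The linear estimate}
Fix a smooth function $\beta\geq0$ of $|y|,$ not identically zero and supported in $\{|y|<1/4\}.$ Let $\scrZ$ be the span of the pairs $(\beta\nu,0)$ and $(0,\xi_{j\alpha}),$ and let $P$ be the $L^2$-projection onto $\scrZ^\perp.$

\begin{prop}\label{prop:linear}
For large $w,$ the operator $P\scrL_A:W^{1,2}\cap\scrZ^\perp\to\scrZ^\perp$ is an isomorphism, and
\[
\|s\|_1\leq C\|P\scrL_As\|.
\]
\end{prop}
\begin{proof}
The operator is a finite-dimensional compression of a self-adjoint elliptic operator, restricted to invariant sections. It has index zero, so it is enough to prove the estimate.

Suppose that this fails. Then there is a sequence with $w\to\infty,$ $\lambda$ convergent, $s\perp\scrZ,$ $\|s\|_1=1,$ and
\begin{equation}\label{contradiction}
\scrL_As=c_0(\beta\nu,0)+\sum c_{j\alpha}(0,\xi_{j\alpha})+o(1)\qquad\text{in }L^2.
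\end{equation}
The coefficients are bounded, since $\|\scrL_As\|\leq C,$ and we may assume that they converge.

First rescale around $O_j.$ The limit $s_\infty\in\scrH$ satisfies
\[
\scrL_\infty s_\infty=\sum_\alpha(\lim c_{j\alpha})\,(0,\chi\kappa_\alpha).
\]
Pairing with each $(0,\kappa_\beta),$ and using Lemma \ref{lemma:taubes} and (\ref{gram}), shows that $c_{j\alpha}\to0.$ Hence $s_\infty$ lies in the span of the $(0,\kappa_\alpha).$ It is also orthogonal to the compactly supported pairs $(0,\chi\kappa_\alpha),$ so it vanishes. By strong local convergence,
\begin{equation}\label{inner}
w^2\|s\|^2_{L^2(\rho\leq R_0/w)}\to0.
\end{equation}

Next, consider the real-valued pairs $\LA s,\nu\RA.$ By (\ref{offdiag}), a subsequence converges weakly in $W^{1,2}_{loc}$ on the complement of the limiting submanifolds $O_j.$ The limit $s_0$ satisfies
\[
\scrL_0s_0=(\lim c_0)\,(\beta,0)
\]
there. By (\ref{sobolev}), the quotient of $s_0$ by the distance to $\bigcup O_j$ lies in $L^2.$ A cutoff argument then shows that the equation holds weakly on all of $S^7.$ Pairing with $(1,0)$ gives $c_0\to0.$ By Lemma \ref{lemma:abelian} and the condition $s\perp(\beta\nu,0),$ we have $s_0=0.$

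Rellich's theorem and (\ref{mass}) now imply that $s\to0$ in $L^2(\rho\geq\varepsilon)$ for each $\varepsilon>0.$ On the other hand, $\|s\|_{L^2(\rho\leq\varepsilon)}\leq C\varepsilon$ by (\ref{sobolev}). Hence $\|s\|\to0.$ We also have $\|\scrL_As\|\to0,$ by (\ref{contradiction}). Together with (\ref{inner}), this contradicts (\ref{coercive}).
\end{proof}

\subsection{The reduced functional}\label{ss:reduced}
The formulas of \S\ref{ss:construction} make sense on $S^7\times\scrP.$ They define a $G$-invariant connection on a bundle over this product, whose restrictions to the slices are the $A_\lambda.$ We use parallel transport in the $\scrP$ directions to compare the bundles for nearby values of $\lambda.$

\begin{prop}\label{prop:reduce}
Let $\eta$ be sufficiently small and $w$ sufficiently large. For each $\lambda\in\scrP,$ there is a unique pair $(u,a)\perp\scrZ,$ small in $\|\cdot\|_1,$ such that $B_\lambda=A_\lambda+a$ satisfies
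\begin{equation}\label{projected}
D_A^*a=c_0\beta\nu,\qquad E(B_\lambda)+D_Au=\sum c_{j\alpha}\xi_{j\alpha}
\end{equation}
for some real numbers $c_0,c_{j\alpha}.$ The pair is smooth, depends smoothly on $\lambda$ in $W^{1,2},$ and obeys
\begin{equation}\label{asmall}
\|(u,a)\|_1\leq C\left(w^{1/2}|\delta|+w^{-1/2}\right).
\end{equation}
The function $\scrF_w(\lambda)=CS(B_\lambda)$ satisfies
\begin{equation}\label{reducedexpansion}
\scrF_w(\lambda)=Nw+S(p)-2w|\delta|^2+O\big((w|\delta|^2)^{3/2}\big)+o(1).
\end{equation}
\end{prop}
\begin{proof}
With $s=(u,a),$ the system (\ref{projected}) reads
\[
P\scrL_As=-P\big(0,\ E(A)+Q(a)\big).
\]
By (\ref{sobolev}), we have
\[
\|Q(a)-Q(a')\|\leq C(\|a\|_1+\|a'\|_1)\|a-a'\|_1.
\]
Existence, uniqueness, and (\ref{asmall}) follow from Proposition \ref{prop:linear}, (\ref{errornorm}), and the contraction principle. Smooth dependence follows from the implicit function theorem.

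For regularity, view the equation as an elliptic system on $S^7/\Sp(1)=S^4.$ In one factor of $Q(a),$ split $a$ into a smooth part and a part that is small in $L^4.$ The latter gives a small perturbation of the invertible operator $\scrL_A+i:W^{1,p}\to L^p$ for both $p=2$ and $p=3.$ Hence $s\in W^{1,3},$ and bootstrapping shows that $s$ is smooth.

Since $s\perp\scrZ,$ we have $(\xi_{j\alpha},a)=0$ and $(D_Au,a)=c_0(u,\beta\nu)=0.$ Thus $(E(B_\lambda),a)=0,$ and (\ref{csexpansion}) becomes
\[
CS(B_\lambda)-CS(A_\lambda)=-\pi^{-4}\left(\tfrac12(E(A),a)-\tfrac16(Q(a),a)\right).
\]
The first term is bounded by $C\|\rho E(A)\|\,\|a/\rho\|=o(1),$ and the second by $C\|a\|_1^3.$ Combining this with (\ref{asmall}) and Proposition \ref{prop:csapprox} proves (\ref{reducedexpansion}).
\end{proof}

\begin{prop}\label{prop:critical}
Let $\eta$ be sufficiently small and $w$ sufficiently large. If $\lambda$ is a critical point of $\scrF_w,$ then $B_\lambda$ is a $\G_2$-instanton.
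\end{prop}
\begin{proof}
Write $B=B_\lambda$ and $c=(c_{j\alpha}).$ Pairing the Bianchi identity $D_B^*E(B)=0$ with $u$ gives
\[
\Big(\sum c_{j\alpha}\xi_{j\alpha}-D_Au,\ D_Au+[a,u]\Big)=0.
\]
Proposition \ref{prop:linear}, applied to $(u,0),$ gives $\|u\|_1\leq C\|D_Au\|.$ Also, $\|[a,u]\|\leq C\|a\|_1\|u\|_1,$ and $\|a\|_1$ is small. Therefore
\begin{equation}\label{ubound}
\|u\|_1\leq C|c|.
\end{equation}
It remains to show that $c=0.$

Fix $l$ and $\gamma\in\{0,\dots,3\}.$ Vary $\lambda$ by $q_l\mapsto e^{\varepsilon e_\gamma}q_l,$ keeping the other $q_j$ fixed and moving the $v_{ij}$ with bounded speed. Denote the covariant derivative in $\varepsilon$ by a dot. Then $\dot A$ is a mixed component of the curvature over $S^7\times\scrP.$ The calculation (\ref{approxcurv}), performed on the product, gives
\[
\dot A=w^{1/2}\kappa_{l\gamma}+O(1+we^{-cw\rho}).
\]
The error term is bounded in $L^2.$ The forms $\dot\xi_{j\alpha}$ are $O(w^{5/2})$ and supported where $\rho\leq C/w,$ so $\|\rho\,\dot\xi_{j\alpha}\|\leq C.$ The section $\beta\nu$ is parallel in the $\scrP$ directions.

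Since $\lambda$ is critical, (\ref{csexpansion}) gives
\begin{equation}\label{criticality}
0=\Big(\sum c_{j\alpha}\xi_{j\alpha}-D_Au,\ \dot A+\dot a\Big).
\end{equation}
Differentiating $(\xi_{j\alpha},a)=0,$ we obtain
\[
|(\xi_{j\alpha},\dot a)|=|(\dot\xi_{j\alpha},a)|\leq C\|a\|_1.
\]
Differentiating $D_A^*a=c_0\beta\nu,$ and pairing with $u\perp\beta\nu,$ we obtain
\[
|(D_Au,\dot a)|\leq C\|\dot A\|\,\|a\|_{L^4}\|u\|_{L^4}\leq Cw^{1/2}\|a\|_1|c|.
\]
By (\ref{coclosed}) and (\ref{ubound}), we have $|(D_Au,\dot A)|=o(1)\,w^{1/2}|c|.$ Finally, $w^{-1/2}(\xi_{j\alpha},\dot A)$ tends to zero for $j\neq l,$ and to a fixed positive multiple of $\mathscr G_{\alpha\gamma}$ for $j=l.$ Dividing (\ref{criticality}) by $w^{1/2},$ we find that
\[
\Big|\sum_\alpha c_{l\alpha}\mathscr G_{\alpha\gamma}\Big|\leq(C\eta+o(1))\,|c|
\]
for all $l$ and $\gamma.$ Since $\mathscr G$ is invertible, this forces $c=0.$ Then $u=0$ by (\ref{ubound}), and $E(B)=0$ by (\ref{projected}).
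\end{proof}

\section{Global picture}\label{sec:global}

In this section, we produce critical points of $\scrF_w$ and prove the theorems stated in the introduction.

\subsection{Existence}
Let $N\geq2,$ and let $\Gamma\subset\SO(3)$ be a finite group, possibly trivial, with a free action on $\{1,\dots,N\}.$ Denote by $\scrC^\Gamma$ the manifold of $N$-tuples of distinct points of $S^2$ satisfying $p_{\gamma j}=\gamma p_j$ for all $\gamma\in\Gamma.$

\begin{thm}\label{thm:general}
Suppose that $\scrU\subset\scrC^\Gamma$ is open and relatively compact, and that the maximum $M$ of $S$ on $\overline\scrU$ is not attained on $\partial\scrU.$ Then, for every sufficiently large even $w,$ there is a $G$-invariant instanton $B_w\in\mathscr M$ with
\[
CS(B_w)=Nw+M+o(1).
\]
\end{thm}
\begin{proof}
Choose $d$ smaller than all of the distances $|p_i-p_j|$ for $p\in\overline\scrU.$ Fix $\eta$ so small that the results of \S\ref{ss:reduced} apply and the term $O((w|\delta|^2)^{3/2})$ in (\ref{reducedexpansion}) is at most $w|\delta|^2.$

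For $\gamma\in\Gamma,$ with lift $\tilde\gamma\in\Sp(1),$ define $\lambda'=\gamma\cdot\lambda$ by
\[
q'_{\gamma j}=\pm q_j\tilde\gamma^{-1},\qquad v'_{\gamma i,\gamma j}=\gamma v_{ij}.
\]
The connection $A_{\lambda'}$ and the corresponding space $\scrZ$ are the pullbacks of those for $\lambda$ by the automorphism $(x,y)\mapsto(\tilde\gamma^{-1}x,y)$ of $\phi.$ By uniqueness in Proposition \ref{prop:reduce}, $\scrF_w$ is $\Gamma$-invariant. A critical point of its restriction to the fixed submanifold $\scrP^\Gamma$ is therefore critical on $\scrP.$

Every $p\in\overline\scrU$ comes from a point of $\scrP^\Gamma$ with $\delta=0.$ Indeed, since the action on indices is free, we may choose $q_j$ and $v_{ij}$ for one index $j$ in each orbit and extend by symmetry. Let $\lambda_w$ maximize $\scrF_w$ on the compact set
\[
\{\lambda\in\scrP^\Gamma\mid p\in\overline\scrU,\ w|\delta|^2\leq\eta^2/2\}.
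\]
Comparing with a point where $\delta=0$ and $S(p)=M,$ we see from (\ref{reducedexpansion}) that $\lambda_w$ satisfies
\[
S(p)-w|\delta|^2\geq M-o(1).
\]
Hence $S(p)\to M$ and $w|\delta|^2\to0.$ For large $w,$ the point $\lambda_w$ is therefore interior, and so critical. By Proposition \ref{prop:critical}, $B_w=B_{\lambda_w}$ is a $\G_2$-instanton. Its Chern-Simons value is given by (\ref{reducedexpansion}). It is irreducible by Lemma \ref{lemma:abelian}, and Proposition \ref{prop:killing} below completes the proof.
\end{proof}

\subsection{Absence of fibrations}

\begin{prop}\label{prop:killing}
For large $w,$ the space $\mathfrak k_w=\{Y\in\mathfrak{so}(8)\mid Y\ip F_{B_w}\equiv0\}$ is zero.
\end{prop}
\begin{proof}
Suppose otherwise. Along a subsequence, $\lambda_w$ converges and $\mathfrak k_w$ converges to a nonzero $G$-invariant subspace $\mathfrak k.$ After a rotation, we may assume that the limit has $q_1=1$ and $q_2=q,$ where $q\notin\C$ because $p_1\neq p_2.$

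By (\ref{asmall}), $F_{B_w}-F_{A_{\lambda_w}}$ is bounded in $L^2.$ If $Y_w\to Y,$ the rescaling of \S\ref{ss:rescale} then shows that
\[
w^{-1}\|Y_w\ip F_{B_w}\|^2\longrightarrow c\sum_j\int_{O_j}|Y^h|^2
\]
with $c>0.$ Here $Y^h$ is the component of $Y$ normal to the associative leaves of $O_j.$ Thus every $Y\in\mathfrak k$ preserves the graph $\{(x,Jx)\},$ where $J$ is left multiplication by any $e^{\bi\theta}$ or $e^{\bi\theta}q.$

Write $Y(x,y)=(Y'x+Ty,\ -T^{t}x+Y''y).$ Preserving the graphs of both $J$ and $-J$ means that
\[
Y''J=JY',\qquad JTJ=-T^t.
\]
The first equation shows that $Y'=Y''$ commutes with left multiplication by $\bi$ and $q.$ It is therefore a right multiplication. The second equation shows that $T$ and $qT$ both anticommute with $\bi.$ Hence $(\bi q-q\bi)T=0,$ and $T=0.$ So $\mathfrak k$ is contained in the span of the $R_a,$ and equals it by $G$-invariance.

Consequently, $\mathfrak k_w$ has a basis $R_a^w\to R_a.$ The real-analytic function
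\[
|R_1^w\wedge R_2^w\wedge R_3^w|^2-\phi(R_1^w,R_2^w,R_3^w)^2
\]
is not identically zero for large $w,$ by (\ref{cos4t}). So the $R_a^w$ span a non-associative 3-plane at a dense set of points. The components of $F_{B_w}$ lie in $\mathfrak g_2,$ and the kernel of an element of $\mathfrak g_2$ is closed under the cross product. Since a non-associative 3-plane generates $\R^7,$ we conclude that $F_{B_w}\equiv0.$ This contradicts $CS(B_w)>0.$
\end{proof}

\subsection{Proof of Theorems \ref{thm:dense} and \ref{thm:main}}
First let $\Gamma$ be trivial. A maximizer of $S$ on $(S^2)^N$ consists of distinct points. For, if two points coincide, we may move them a distance $\varepsilon$ in opposite directions along a great circle. This increases $S$ by at least $2\varepsilon-O(\varepsilon^2).$ Hence $\scrU=\{S>M_N-\varepsilon\}$ satisfies the hypothesis of Theorem \ref{thm:general} for small $\varepsilon.$

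Next, let $\Gamma=\Z_N$ act by rotations about an axis, and cyclically on the indices. Then $\scrC^\Gamma$ consists of the regular $N$-gons inscribed in circles of latitude. On a circle of radius $R,$
\[
S=\frac N2\sum_{k=1}^{N-1}2R\sin\frac{\pi k}N=RN\cot\frac\pi{2N}.
\]
We may take $\scrU=\{R>1/2\}.$ This proves Theorem \ref{thm:main}.

Finally, we have
\[
N\cot\frac\pi{2N}=\frac{2N^2}\pi-\frac\pi6+O(N^{-2}).
\]
Since $2/\pi$ is irrational, Weyl's equidistribution theorem shows that these numbers are dense modulo $\Z.$ Each of them is a limit of $CS(B_w)$ modulo $\Z,$ by Theorem \ref{thm:main}. This proves Theorem \ref{thm:dense}. \qed

\subsection{Discussion}
The cone over $B_w$ is a $\Spin(7)$-instanton with structure group $\SU(2)$ and an isolated singularity. Normalize the energy density so that the unit-charge instanton transverse to a Cayley plane has density one. The density at the vertex is then $CS(B_w).$ By Theorem \ref{thm:dense}, the densities of isolated $\SU(2)$ singularities in dimension eight are dense modulo $\Z.$ None of these cones is Hermitian-Yang-Mills for a constant orthogonal complex structure $J,$ since the Killing field $J\vec r$ would then annihilate its curvature.

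Our bundles are equivariant for the free action of $\Sp(1),$ so they are topologically pulled back from $S^4.$ According to Crowley and Goette \cite{crowleygoette}, the Hopf pullback of a bundle with $c_2=\kappa$ has class $\kappa(\kappa+1)/2$ in $\pi_6(S^3)=\Z_{12}.$ As $\kappa$ may be taken positive, each of our bundles also carries a pulled-back ASD instanton, which can serve as the reference connection in Donaldson's conjecture. It follows that, already for $\SU(2),$ the integrality hypothesis in that conjecture cannot be removed. Nor can it be weakened to the hypothesis that $CS$ lies within some fixed $\varepsilon>0$ of an integer.

We have not settled the conjecture itself. For $N=2,$ the difference $CS(B_w)-(2w+2)$ tends to zero, and our estimates do not determine whether it can vanish. Our method also does not reach the classes $2,5,8,11\in\Z_{12},$ which are not of the form $\kappa(\kappa+1)/2.$

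\begin{question}
Does each of the twelve $\SU(2)$-bundles over the round $S^7$ carry a $\G_2$-instanton?
\end{question}

\end{document}
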